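# SHEETS OF A JACOBIAN PAIR

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial map of the plane with nonzero constant jacobian and at most eight sheets is invertible. If it has any number $d$ of sheets and primitive monodromy, then up to automorphisms its degree is at most $6d^7$.

## Section 1: Introduction

Let $F$ and $G$ be polynomials in $X$ and $Y$ over an algebraically closed field $k$ of characteristic zero. They form a **Jacobian pair** if $J(F,G)=F_XG_Y-F_YG_X$ is a nonzero constant. Put $K=k(F,G)$ and $L=k(X,Y)$, and call $d=[L:K]$ the **number of sheets**. The Jacobian Conjecture asserts that $k[F,G]=k[X,Y]$. It was the motive for the study of contact trees by Abhyankar and Assi [AA].

In three variables the conjecture is now known to fail. Alpöge's example has three sheets, and Gallagher obtained every larger number (see [Ga]). In two variables it is open, and we do not settle it. We prove the following.

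**Theorem A.** *If a Jacobian pair has $d\le 8$, then $k[F,G]=k[X,Y]$.*

**Theorem B.** *Suppose that, for a Jacobian pair, no field lies strictly between $K$ and $L$. Then, after automorphisms of the two planes, $F$ and $G$ have degrees at most $6d^7$. If the Galois group is doubly transitive, the bound is $12d^4$.*

The case $d\le2$ of Theorem A is classical. Orevkov [Or] treated $d=3$, Domrina and Orevkov [DO], [Do] treated $d=4$, and Żołądek [Zo] reached $d=5$, which to our knowledge is the previous record. The preprint [Ms] announces the conjecture for prime $d$. We assume none of these results.

The familiar inequalities, beginning with Bézout's, bound $d$ in terms of the degrees (see [Xu]). Theorem B goes in the opposite direction, and so reduces the primitive case with a given $d$ to a finite computation.

The new ingredient is a global inequality. We apply the **Hodge Index Theorem**, on the Galois closure of $L/K$, to the curves along which two sheets come together. Combined with the spectral gap of a graph on the sheets, it bounds the characteristic sequence of the contact tree in terms of $d$. The idea of using the Index Theorem on a fibre product of coverings comes from Kulikov's work [Ku] on Chisini's conjecture.

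Sections 2 to 4 describe the pair at infinity, by deformations and trees in the manner of [AA]. Much of this material is known in other forms. Major and minor roots are due to Moh [Mo]. The numerical relations are akin to those of Heitmann [He] and Guccione–Guccione–Valqui [GGV], and the rational functions at the vertices occur in Borisov [Bo]. We include proofs in the form we need. Section 5 gives the inequality, Section 6 proves Theorem B, and Sections 7 and 8 prove Theorem A.

## Section 2: Deformations

From now on $(F,G)$ is a Jacobian pair with $k[F,G]\ne k[X,Y]$. By the Lefschetz principle we take $k=\mathbb C$. We use the standard normal form, which goes back to Abhyankar; see [Es, 10.2.1 and 10.2.21] and [GGV, Section 4].

**(DE1)** *After automorphisms of the two planes, $J(F,G)=1$, and there are integers $0<a<b$ and coprime integers $m,n\ge2$ with the following property. The monomials $X^{ma}Y^{mb}$ and $X^{na}Y^{nb}$ occur in $F$ and $G$ respectively, and each is divisible by all the other monomials of its polynomial.*

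All series are in descending powers, and dots denote lower terms. A **bud** is a pair $(\phi,\theta)$, where the **level** $\theta$ is rational and $\phi$ is a finite sum of terms $cX^j$ with rational $j>\theta$. A Puiseux series $y(X)$ **lies in** the bud if $Xy(X)-\phi$ has degree at most $\theta$. Let $N$ be the least common denominator of the exponents of $\phi$, and let $r$ be the denominator of $N\theta$. The **deformation** $XY=\phi+ZX^\theta$ gives
$$F=p(Z)X^\lambda+\cdots .$$
Here $\ell=\deg p$ is the number of roots of $F$ lying in the bud, and $p$ is a power of $Z$ times a polynomial in $Z^r$.

Suppose $\lambda>0$. Solve for $X$ as a Puiseux series in $F$, with coefficients algebraic in $Z$, and expand $FG$. The identity
$$d\log F\wedge d(FG)=X^\theta\,d\log X\wedge dZ$$
gives
$$FG=\psi(F)+\zeta(Z)F^\epsilon+\cdots,\qquad \epsilon=\theta/\lambda,\qquad \zeta'=\lambda^{-1}p^{-\epsilon}, \tag{DE2}$$
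where $\psi$ has constant coefficients and exponents greater than $\epsilon$. Let $M$ be the least common denominator of these exponents. Write $M\epsilon=\alpha/\nu$ in lowest terms with $\nu>0$, and put $u=\zeta^\nu$.

**Lemma (DE3).** *The $X$-degree of the deformation defines a valuation of $L$, with value group $(Nr)^{-1}\mathbb Z$ and residue field $\mathbb C(Z^r)$. Its restriction to $K$ has value group $\lambda(M\nu)^{-1}\mathbb Z$ and residue field $\mathbb C(u)$. The polynomial $p$ is an $M$-th power. If $e$ is the ramification index, then*
$$Nr\lambda=eM\nu,\qquad Nr\theta=e\alpha,\qquad \mathrm{GCD}(r,e\alpha)=1.$$

*Proof.* We have $\mathbb C(F,\psi)=\mathbb C(F^{1/M})$. Let $Q_1$ be the minimal polynomial of $\psi$ over $\mathbb C(F)$, and let $Q_0$ be the polynomial of degree less than $M$ with $Q_0(\psi)=F^{1/M}$. A Puiseux series beginning with $\psi$ has at least $M$ conjugates. So no root of $Q_0$, and no root of $Q_1$ except $\psi$, begins with $\psi$. Hence $Q_0(FG)$ and $Q_1(FG)$ have leading terms $F^{1/M}$ and $cF^{j/M}\zeta F^\epsilon$.

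Since $\zeta$ is not constant, the leading terms of elements of $K$ are therefore exactly the homogeneous rational functions of $F^{1/M}$ and $\zeta F^\epsilon$. Likewise, those of $L$ are the homogeneous rational functions of $X^{1/N}$ and $ZX^\theta$. All the assertions follow. ∎

Thus, up to scale, the restriction to $K$ is the valuation of the bud $(\psi,\epsilon)$ of the $(F,G)$-plane.

Let $\eta>0$ be small. For a root $c$ of $p$, of multiplicity $\ell_c$, the buds $(\phi+cX^\theta,\theta-\eta)$ form the **lower edge** at $c$. The buds $(\phi,\theta+\eta)$ form the **upper edge**; for it we put $c=\infty$ and $\ell_c=\ell$. On each edge $p$ is a monomial of degree $\ell_c$.

**Lemma (DE4).** *We have $\ell_c\epsilon\ne1$. On the edge at $c$, the sum $\psi$ is replaced by $\psi+\zeta(c)F^\epsilon$ if $\zeta(c)$ is finite, and is unchanged otherwise.*

*Proof.* If $\ell_c\epsilon=1$, the algebraic function $\zeta$ would have a logarithmic singularity. Let $\psi_1$ be the proposed sum, and expand $FG-\psi_1(F)$ in powers of $X$ by the binomial series. By (DE2) the leading term is $X^\theta$ times a function asymptotic to a nonzero multiple of $Z-c$, or of $Z$ if $c=\infty$. The pole orders at $c$ of the later coefficients grow at most linearly. So for small $\eta$ we may substitute $Z=c+Z_1X^{-\eta}$, or $Z=Z_1X^{\eta}$, termwise. We get $FG-\psi_1(F)=c_1Z_1X^{\theta\mp\eta}+\cdots$ with $c_1\neq0$. The exponents of $\psi_1$ exceed the new $\epsilon$, and this proves the claim. ∎

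The same computation works at an irrational level. There the leading term of $FG-\psi(F)$ is a multiple of $ZX^\theta$, and $\psi$ is locally constant. So (DE4) accounts for all changes of $\psi$ along an interval of levels.

## Section 3: Trees

The buds with $\ell>0$, taken up to conjugacy, form the **tree** of $F$. A bud has $N$ conjugates, and its lower edges correspond to the values $c^r$. Along a path, $\lambda$ is a continuous piecewise linear function of $\theta$ with slope $\ell$.

Where $\lambda>0$, the **type** of an edge is the pair
$$(\kappa,\Delta)=\bigl(\ell/M,\ N(\ell\theta-\lambda)/M\bigr),$$
computed at any of its buds. Here $\kappa$ is a positive integer and $\Delta\ne0$. The edge is **major** if $\Delta>0$ and **minor** if $\Delta<0$. As we descend along major edges, $\epsilon$ increases and $\psi$ only loses its last terms. As we descend along minor edges, $\epsilon$ decreases and $\psi$ only gains terms.

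A bud is **plain** if $p$ has a single root and $M$ is the same on both of its edges. The two edges then have the same type. A **vertex** is a bud which is not plain and whose upper edge is major.

**Lemma (TR1).** *At a vertex we have $\nu\ge2$ and $\alpha>0$, and $u$, as a function of $Z^r$, is finite and nonzero at $\infty$. If $h$ is its multiplicity there, then $u$ has exactly $h+1$ distinct zeros and poles. Number them $0,\dots,h$, where number $0$ is the origin if $r>1$, and is a pole if $r=1$.*

*Let $\rho_i$ be the order of the pole number $i$, counted negatively for a zero. Let $M\kappa_i\ge0$ be the multiplicity in $p$ of a corresponding value of $Z$. Then the lower edges have the types $(\kappa_i,e\rho_i)$ with $\kappa_i>0$, and the upper edge has type $(\kappa^*,eh)$, where*
$$\kappa_0\alpha-\nu=r\rho_0,\qquad \kappa_i\alpha-\nu=\rho_i\quad(i\ge1),\qquad \kappa^*\alpha=rh+1. \tag{TR2}$$

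*Proof.* Since $\ell\epsilon>1$, we have $\alpha>0$ and $\zeta(\infty)$ is finite. Near a point $c$ of multiplicity $M\kappa\ge0$ in $p$, equation (DE2) gives
$$\zeta=\text{constant}+(Z-c)^{1-\kappa\alpha/\nu}\cdot\text{unit}.$$
If the exponent lies strictly between $0$ and $1$, the constant vanishes, because $\zeta^\nu$ is rational. So every root of $p$ is a zero or pole of $u$, and the orders are as stated. At every finite point which is neither a zero nor a pole we have $du/dZ\ne0$. In particular, if $r>1$, the origin is a zero or pole. It follows that $du/u$ has no finite zero on the $Z^r$-line.

If $u(\infty)=0$, then $du/u$ has no zero at all, and so has only one finite pole. Then $p$ has a single root, and the bud is plain by (DE4). If $\nu=1$, the same reasoning applied to $\zeta-\zeta(\infty)$ shows that the bud is plain. So $u(\infty)\ne0$ and $\nu\ge2$. Now $du/u$ vanishes to order $h-1$ at $\infty$, and hence has $h+1$ poles.

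By (DE4), the value of $M$ is unchanged on the lower edges and becomes $M\nu$ on the upper edge. Thus $\zeta-\zeta(\infty)$ behaves like $Z^{1-\kappa^*\alpha}$, which gives the last equation. The types follow from (DE3). ∎

We always have $h\le\deg u$. Also $\sum\rho_i=0$, so (TR2) gives
$$\rho_0\kappa^*=h\kappa_0-\kappa_1-\dots-\kappa_h. \tag{TR3}$$

For $\theta>1$ the tree consists of the buds $(0,\theta)$. By (DE1), its **top edge**, which lies above all vertices, has type
$$(\kappa_\infty,\Delta_\infty)=\bigl(mb/M_\infty,\ m(b-a)/M_\infty\bigr),\qquad\text{so that}\quad\kappa_\infty>\Delta_\infty>0. \tag{TR4}$$
Let $\psi_\infty$ be the sum $\psi$ at a bud of this edge with $\theta>1$. Its leading exponent is $1+n/m$.

We descend along major edges until $\epsilon=1+n/m$, and call the bud so reached a **leaf**. The descent can always be continued, since $\zeta$ must have a pole. It reaches a leaf while $\lambda>0$, since $\epsilon$ would tend to $\infty$ as $\lambda\to0$. We discard everything below the leaves.

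At a leaf we have $\psi=0$, $\nu=m$ and $\alpha=m+n$. Writing $G=q(Z)X^{n\lambda/m}+\cdots$, we get $pq'-(n/m)p'q=1/\lambda$. So $p$ and $q$ are coprime with simple roots, and $u=q^m/p^n$. A leaf is a vertex. By (TR2), the type $(\kappa,\Delta)$ of its upper edge, which we also call the type of the leaf, satisfies
$$r\mid m\ \text{ or }\ r\mid n,\qquad \Delta=e\,\frac{\kappa(m+n)-1}{r},\qquad \deg u=\frac{mn\kappa}{r}, \tag{TR5}$$
where the fractions are integers. We call $e\deg u$ the **size** of the leaf.

On any path from a leaf to the top, the vertices occur exactly where $\epsilon$ passes a characteristic exponent $\epsilon_1>\dots>\epsilon_g$ of $\psi_\infty$. A vertex with $\epsilon=\epsilon_j$ has **rank** $j$, so that leaves have rank $1$. All vertices of rank $j$ restrict to the same valuation of $K$, up to scale, and have the same pair $(\nu_j,\alpha_j)$. Put $M_j=\nu_1\cdots\nu_j$, so that $\epsilon_j=\alpha_j/M_j$ and $M_g=M_\infty$. The invariant which we shall bound is $\tau=\tau_g$, where
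$$\tau_0=-1,\qquad \tau_j=\nu_j^2\tau_{j-1}+(\nu_j-1)\alpha_j. \tag{TR6}$$
Note that $\tau_1=mn-m-n\ge1$.

Every edge below a minor edge is minor. We follow such edges down to $\lambda=0$, and call the bud so reached an **end**. At an end $\theta<0$. Also $G$ has degree $0$ there, since it has degree $n\lambda/m$ along the way.

Interchanging $X$ and $Y$ gives a **second tree**. Its buds of level greater than $1$ give the same monomial valuations as those of the first tree. For them $\ell\theta-\lambda=m(a-b)<0$. So all edges of the second tree are minor.

## Section 4: Dicriticals

At an end of the first tree, define the **index** $\mu=-Nr\theta$, and use the **chart**
$$X=T^{-Nr},\qquad XY=\phi+ZT^\mu .$$
For the second tree interchange $X$ and $Y$. Then $F,G\in\mathbb C[T,Z]$ and $F(0,Z)=p(Z)$. The jacobian with respect to $(T,Z)$ is a nonzero multiple of $T^{\mu-1}$. The group $C_r$ of $r$-th roots of unity acts by $(T,Z)\mapsto(\omega T,\omega^{-\mu}Z)$. It fixes $X$ and $Y$, and it acts freely off the origin.

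Let $V$ be the normalization of the $(F,G)$-plane in $L$. It contains the $(X,Y)$-plane as an open set.

**Lemma (DC1).** *The complement of the $(X,Y)$-plane in $V$ is a disjoint union of curves $D\cong\mathbb C$, one for each end of the two trees. Near $D$, the surface $V$ is the quotient by $C_r$ of a neighbourhood of the line $T=0$.*

*Proof.* By normality each chart maps to $V$. This map is quasi-finite, and hence open. Two points with $Z$ bounded and $T\ne0$ small give the same $(X,Y)$ only if they belong to the same end and differ by $C_r$. By openness the quotients therefore inject into $V$ near $T=0$, with disjoint images. Since $V$ is normal, they embed.

Now take a branch at infinity on which $F$ and $G$ are bounded. Follow it down the first tree if $X\to\infty$, and down the second otherwise. It cannot leave the tree while $\lambda>0$. It cannot lie in a leaf, since there $p$ and $q$ are coprime. So it lies in an end. ∎

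We call these curves **dicriticals**. Those of the second tree are **principal**. Those of the first tree are **lateral**; each is **attached** to the vertex at which its path leaves the major edges.

Let $\mu_P$ be the local degree of $V\to\mathbb C^2$ at $P$. On $D$ we have $\mu_P\ge\mu$, with equality at general points. Define the **weight** of $D$ by
$$w=\mu+\sum_{P\in D}(\mu_P-\mu).$$
The first assertion of the next lemma is equivalent to a formula of Xu [Xu], and the second is due to Orevkov [Or].

**Lemma (DC2).** *The sizes of the leaves add up to $d$. The weights of the dicriticals add up to $d-1$. In the chart of a dicritical, the scheme $F_Z=G_Z=0$ has length $rw-\mu$.*

*Proof.* The number $d$ counts the poles of $G$ on the curve $F=0$. A leaf has $N$ conjugates, each containing $m\kappa$ roots of $F$, and $G$ has degree $n\lambda/m$ on each of these roots. The product of these three numbers is the size of the leaf. On all other branches $G$ is bounded.

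For the second assertion, integrate $\mu_P$ over $V$ with respect to the Euler characteristic. Summing over fibres gives $d$, while (DC1) gives $1+\sum w$.

For the third, work at a point of $T=0$. Subtract constants so that $F$ and $G$ vanish there, and let $I$ denote intersection multiplicity. The jacobian gives
$$I(F_Z,F_T)+I(F_Z,G_Z)=(\mu-1)\bigl(I(F,T)-1\bigr).$$
The Lê–Greuel formula [Le] says that $I(F,J)=I(F_T,F_Z)+I(F,G)-1$, and here $I(F,J)=(\mu-1)I(F,T)$. Hence $I(F_Z,G_Z)=I(F,G)-\mu$. Now $I(F,G)$ is $r\mu_P$ at the origin and $\mu_P$ elsewhere. Summing gives $rw-\mu$. ∎

**(DC3)** *The expansion of $FG$ in powers of $F$ at the infinite point of $D$ begins, up to conjugacy, with the sum $\psi$ of any minor edge above its end.*

Indeed, at distance $\eta$ above the end we have $\lambda=\ell\eta$. The terms of $F$ and $G$ involving $T$ have degree below a fixed negative number, so they affect the expansion only at exponents tending to $-\infty$ as $\eta\to0$.

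For a lateral dicritical attached at rank $j$, this expansion agrees with $\psi_\infty$ above the exponent $\epsilon_j$ and has no term $F^{\epsilon_j}$. For a principal dicritical it begins with $\psi_\infty$. Since $F$ has degree $\ell/r$ on $D$, in the principal case
$$\sigma=\ell/(rM_\infty)$$
is a positive integer.

**(DC4)** *A minor edge of type $(1,-\Delta)$ leads to a single dicritical, of index $\Delta$.*

Indeed, $p$ remains the $M$-th power of a linear polynomial, so every bud is plain until the end. There $N\theta=-\Delta$.

**Lemma (DC5).** *For a principal dicritical, $\phi$ has a term with negative exponent, and $\mu\ge2$. Summing over the principal dicriticals, we have*
$$\sum Nr\sigma=\kappa_\infty-\Delta_\infty .$$
*If there is only one, then $\mu\sigma\ge\Delta_\infty$, with equality exactly when $N=1$.*

*Proof.* Consider a bud of the second tree with $\theta>0$. As in (TR1), each root $c$ of $p$ is a zero of $u$, of order $\nu(1-\ell_c\epsilon)$ in $Z$. But $u$ is a polynomial in $Z$ of degree $\nu(1-\ell\epsilon)$. So $p$ has only one root.

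The form $Y\,dX-G\,dF$ is exact. Hence $XY$ has no constant term on any root of $F$, a fact due to Makar-Limanov [ML]. So the second tree does not split at any level $\theta\ge0$, and the nonnegative exponents of $\phi$ are positive integers.

If $\phi$ had no negative exponent, then $F$ and $G$ would be bounded, hence constant, on the polynomial curve $X=\phi(Y)/Y$. This contradicts $J(F,G)=1$. So $\theta<-1/N$ at the end, and $\mu\ge2$.

The displayed sum counts the $ma$ roots of $F$. At level $0$ we have $\lambda=M_\infty\Delta_\infty$, and below it the slope of $\lambda$ is at most $ma$. Thus $(\kappa_\infty-\Delta_\infty)|\theta|\ge\Delta_\infty$ at an end, with equality exactly when that one bud contains all the roots. This gives the last assertion. ∎

Let $W$ be the total weight of the lateral dicriticals. By (DC2) and (DC5),
$$W\le d-3. \tag{DC6}$$

## Section 5: The Index Inequality

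Let $D$ be a principal dicritical and let $\gamma=\pm1$. Glue to its chart the plane with coordinates $T'=TZ^{-\gamma}$ and $Z'=1/Z$. The line $T=0$ closes up to a curve of self-intersection $\gamma$. Let $U$ be a small $C_r$-stable neighbourhood of that curve. Give $(T,Z)$ the weights $(\gamma,1)$. We call $\gamma$ **admissible** for $D$ if the following hold.

- (a) $F$ has weighted degree $\ell$.
- (b) $U/C_r$ is a neighbourhood of the closure $\overline D$ of $D$ on a normal projective model $\mathcal X$ of $L$.
- (c) Up to scale, the weighted degree is the valuation of a bud on the path from the highest vertex to the end of $D$, and $\epsilon=(\gamma\mu+1)/\ell$ at that bud.

Put $\theta_0=\theta+1/(Nr)$, where $\theta$ is the level of the end. Call $D$ **good** if every root of $F$ on which $XY-\phi$ has degree less than $\theta_0$ lies in the end.

**Lemma (IN1).** *There is a good principal dicritical. For a good one, $\gamma=-1$ is admissible. The neighbourhoods of distinct good ones have disjoint images in the $(X,Y)$-plane.*

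*Proof.* All exponents of $\phi$ are at least $\theta_0$. Descend the second tree, choosing a nonzero root of $p$ at each splitting. Then every splitting level is an exponent of $\phi$, so the end reached is good.

For good $D$, the weights $(-1,1)$ give the bud of level $\theta_0$ above the end. This proves (a) and (c). On $U$, the quotient $(XY-\phi)/Y^{\theta_0}=T'$ is small, which gives the disjointness.

For (b), form $Q_0$ and $Q_1$ as in (DE3), but for $\phi$ over $\mathbb C(Y)$. On $U$, the functions $Q_0(XY)$ and $Q_1(XY)$ equal $Y^{1/N}$ and $cY^{j/N}(XY-\phi)$, up to units which are $1$ on the central curve. The quotient of the glued surface by $C_r$ is a toric surface with torus coordinates $Y^{1/N}$ and $XY-\phi$. The elements $Q_0$ and $Q_1/(cQ_0^j)$ of $L$ therefore define a rational map to this toric surface which embeds $U/C_r$. Take for $\mathcal X$ the normalization in $L$ of a projective completion of the toric surface. ∎

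Let $\Gamma$ be the Galois group of the Galois closure of $L/K$. It permutes the $d$ embeddings of $L$, which we number $1,\dots,d$. Fix a $\Gamma$-orbit $O$ of unordered pairs, and regard it as a graph. Let $v$ be its valency and $\beta$ the second largest eigenvalue of its adjacency matrix. Sums over $i,j$ will run over ordered pairs adjacent in $O$.

Let $\Sigma$ be a smooth projective model of the Galois closure on which $\Gamma$ acts, and on which the $d$ maps $\pi_i:\Sigma\to\mathcal X$ are morphisms. **We divide all intersection numbers on $\Sigma$ by $|\Gamma|$.** On normal surfaces we use Mumford's pullbacks and intersection numbers [Mu]. Put $D_i=\pi_i^*\overline D$ and $S=\sum D_i$. Then $\sum D_i^2=\overline D^{\,2}=\gamma/r$.

**Lemma (IN2).** *Let $\gamma$ be admissible for $D$. There are an integer $t\ge0$ and a $\Gamma$-equivariant family of $\mathbb Q$-divisors $R_{ij}=R_{ji}$, with $R_{ij}$ supported over $\overline D$ under $\pi_i$, such that*
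$$\sum_jR_{ij}=tD_i,\qquad \sum_{i,j}R_{ij}^2\ \ge\ \frac{\gamma t+\mu-1}{r}-(w-1).$$
*As $O$ varies, the numbers $t$ add up to $\mu-1$. Moreover, if $S'$ and $\sigma'$ belong to a principal dicritical $D'$ with an admissible chart, possibly $D$ itself, then*
$$S\cdot S'\ \ge\ \sigma'\Bigl(\sigma\tau+\frac{\gamma\mu+1}{r}\Bigr).$$

*Proof.* **Local form.** At the infinite point of the central curve of $U$, condition (a) lets us write $F=\xi^{-\ell}$, where $\xi$ is $Z'$ times a unit. By the jacobian, $\partial G/\partial T'$ with $\xi$ fixed is $\xi^jT'^{\mu-1}$ times a unit, for some integer $j$. Integrating, we get
$$G=\Psi(\xi)+\xi^j\eta^\mu,$$
where $\eta$ is $T'$ times a unit. At a general point of the central curve the same holds with $\xi=F$ and $j=0$.

Consider the fibre product of $U$ with itself over the $(F,G)$-plane. At the points just considered, its nondiagonal branches containing the diagonal copy of the central curve are the $\mu-1$ graphs of
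$$(\xi,\eta)\mapsto(\xi,\omega\eta),\qquad \omega^\mu=1,\quad\omega\ne1 .$$

**The divisors.** Let $\mathcal W$ be the normalization of the union of the surfaces $(\pi_i,\pi_j)(\Sigma)\subset\mathcal X\times\mathcal X$, with $i,j$ adjacent. Let $C\subset\mathcal W$ be the sum of the curves mapping onto the diagonal copy of $\overline D$. Let $R_{ij}$ be the pullback of $C$ by $(\pi_i,\pi_j)$, and let $t$ be the number of the above graphs which belong to $\mathcal W$.

The first projection $\mathcal W\to\mathcal X$ takes $C$ to $t\overline D$. It is quasi-finite at every point of $C$: over $D$ this follows from (DC1), and at infinity from the local form. So near $C$ the surface $\mathcal W$ agrees with a finite covering of $\mathcal X$. Taking norms gives $\sum_jR_{ij}=tD_i$. Counting degrees gives $\sum R_{ij}^2=C^2$.

**Self-intersection.** Pull back $\mathcal W$ to $U\times U$ and normalize. Let $\widetilde C$ be the curve lying over the diagonal copy of the central curve. The quotient by $C_r\times C_r$ is a neighbourhood of $C$. The pullback of $C$ is the sum of $r$ translates of $\widetilde C$, without common components. Hence $C^2\ge\widetilde C^2/r$.

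By the local form,
$$\operatorname{div}(T_1-T_2)=\widetilde C+A-\gamma E .$$
Here $E$ is the curve $\xi=0$ on the $t$ graphs at infinity, so $E\cdot\widetilde C=t$. Near $\widetilde C$ the divisor $A$ is effective, has no component in $\widetilde C$, and meets it only at finite points. Therefore $\widetilde C^2=\gamma t-A\cdot\widetilde C$.

To estimate $A\cdot\widetilde C$, let $\Lambda$ be the scheme in $(T,Z_1,Z_2)$-space defined by
$$\frac{F(T,Z_1)-F(T,Z_2)}{Z_1-Z_2}=\frac{G(T,Z_1)-G(T,Z_2)}{Z_1-Z_2}=0 .$$
By (DC2), near the plane $Z_1=Z_2$ it is a complete intersection curve, meeting that plane with total multiplicity $rw-\mu$.

The fibre product of the chart with itself is a reduced complete intersection. Off the diagonal, $\Lambda$ is its section by $T_1=T_2$. So the cycle of $\Lambda$ is the sum of the divisors of $T_1-T_2$ on the nondiagonal components. It contains the image of $A$. It also contains the $r-1$ lines $T=0$, $Z_2=\omega^{-\mu}Z_1$, which come from the graphs of the nontrivial elements of $C_r$. Each of these lines meets the plane once.

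Since $Z_1-Z_2$ vanishes on $\widetilde C$, we conclude that
$$A\cdot\widetilde C\le rw-\mu-(r-1).$$
This proves the first inequality.

**The product $S\cdot S'$.** Let $H(F,G)$ be the equation of the image cycle of $D'$. Over the $(F,G)$-plane we have $S'=\operatorname{div}H$. So $S'-\operatorname{div}H$ lies over infinity, where it is at least $-\operatorname{div}H$. Only one curve of $\mathcal X$ over infinity meets $\overline D$, namely $Z'=0$. The projection formula therefore gives
$$S\cdot S'\ge r^{-1}\cdot(\text{weighted degree of }H).$$

Up to a constant, $H=\prod F^{-1}(FG-\chi)$, where $\chi$ runs over the $\sigma'M_\infty$ conjugate expansions of $FG$ along $D'$, counted with multiplicity. By (DC3), the proportion of them which first differ from $\psi_\infty$ at the exponent $\epsilon_j$ is $(\nu_j-1)/M_j$. By (c), for these the weighted degree of $FG-\chi$ is $\ell\epsilon_j$. For the remaining proportion $1/M_\infty$, it is at least $\gamma\mu+1$. Thus
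$$S\cdot S'\ \ge\ \sigma\sigma'M_\infty^2\Bigl(-1+\sum_j\frac{(\nu_j-1)\alpha_j}{M_j^2}\Bigr)+\sigma'\,\frac{\gamma\mu+1}{r}.$$
By (TR6) this is the second inequality. ∎

**Lemma (IN3).** *Let $R_{ij}=R_{ji}$ be any equivariant family of $\mathbb Q$-divisors indexed by $O$. Put $R_i=\sum_jR_{ij}$ and $R=\sum R_i$. Then*
$$\frac{v-\beta}{dv}\,R^2\ \le\ 2\sum_iR_i^2-(v+\beta)\sum_{i,j}R_{ij}^2 .$$

*Proof.* Put $x_{ij}=R_{ij}-R/(dv)$ and $x_i=\sum_jx_{ij}$. These classes are orthogonal to every $\Gamma$-invariant class, and in particular to an ample one. By the Hodge Index Theorem, minus the intersection form is a Euclidean inner product on their span, modulo numerical equivalence. Put
$$E_1=\sum\|x_i\|^2=\frac{R^2}{d}-\sum R_i^2,\qquad E_2=\sum\|x_{ij}\|^2=\frac{R^2}{dv}-\sum R_{ij}^2 .$$
We have $2E_1=\sum\langle x_{ij},x_i+x_j\rangle$. Since $\sum x_i=0$, we also have $\sum\|x_i+x_j\|^2\le2(v+\beta)E_1$. The Cauchy–Schwarz inequality gives $2E_1\le(v+\beta)E_2$, which is the assertion. ∎

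Suppose now that $\Gamma$ is doubly transitive. Then $v=d-1$, $\beta=-1$ and $t=\mu-1$. For a nonempty set of good principal dicriticals put
$$\Theta=\sum(\mu-1)\sigma,\qquad \Xi=\sum(\mu-1)^2/r .$$
Add their families $R_{ij}$, taking $\gamma=-1$ and a common $\Sigma$. By (IN1) there are no cross terms in $R_{ij}^2$ or $R_i^2$. So (IN2) and (IN3) give
$$\Theta^2\tau\ \le\ (d-1)(d-2)\sum(w-1)-(2d-2-\Theta)\,\Xi . \tag{IN4}$$
For a single good dicritical, it follows that
$$\tau\ \le\ (d-1)(d-2)(w-1)\ \le\ (d-1)(d-2)(d-2-W). \tag{IN5}$$
This is clear if $\Theta=1$. If $\Theta\ge2$, use $\Xi/\Theta\le\mu-1\le w-1$ and $d\ge3$.

## Section 6: Bounding the Degree

**Lemma (DB1).** *In the normal form (DE1), the degrees of $F$ and $G$ are at most $12d\tau$.*

*Proof.* Put $P=\nu_2\cdots\nu_g$. We claim that $\kappa\le(P+1)\Delta$ on every major edge. At a leaf, $\kappa\le\Delta$ by (TR5). Consider a higher vertex. If number $0$ is a zero, then $r\le\nu\le P$, and the claim follows from $\kappa^*\le rh+1$. If number $0$ is a pole, then (TR3) gives $\kappa^*/(eh)\le\kappa_0/(e\rho_0)$, and the claim follows by induction.

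Since $h\le\deg u$ at every vertex, (DC2) gives $\Delta_\infty\le d$. So $b=P\kappa_\infty\le2P^2d$. The degrees are at most $2b\max(m,n)$. Finally, $\max(m,n)\le3\tau_1$ and $P^2\tau_1\le\tau$. ∎

**Proof of Theorem B.** If the pair is an automorphism there is nothing to prove. Otherwise take a good principal dicritical. Since $\mu\ge2$, some orbit $O$ has $t\ge1$. The group $\Gamma$ is primitive, so the graph $O$ is connected. By Fiedler's bound [Fi] for connected graphs on $d$ vertices,
$$v-\beta\ge2\bigl(1-\cos(\pi/d)\bigr)\ge4/d^2 .$$
Now (IN2) and (IN3), with $\gamma=-1$, give
$$\tau\ \le\ \mu-1+\frac{2dv^2(w-1)}{v-\beta}\ \le\ \frac{d^6}{2}.$$
If $\Gamma$ is doubly transitive, (IN5) gives $\tau\le d^3$. In both cases apply (DB1). ∎

## Section 7: Small Trees

In this section and the next we assume $d\le8$, so that $W\le5$. Call a major edge **steep** if $\kappa>\Delta$. The top edge is steep. A vertex of rank at least $2$ is **simple** if it has only one major lower edge, and is a **fork** otherwise. Note that a minor lower edge requires $\alpha<\nu$.

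**Lemma (ST1).** *Suppose that the upper edge of a vertex of rank at least $2$ is steep, and that none of its lower edges is. Then number $0$ is a zero, and $\nu\ge r>e\alpha\ge2$.*

*Proof.* From $\kappa^*\ge eh+1$ and (TR2) we get $r\ge e\alpha$. If number $0$ were a pole, then $\kappa_0\alpha>r\rho_0\ge e\alpha\rho_0$, and its edge would be steep. So it is a zero, and $r\le\nu$. At a pole we have $\nu=\kappa_i\alpha-\rho_i\le\rho_i(e\alpha-1)$, so $e\alpha\ge2$. Finally, $r$ is coprime to $e\alpha$. ∎

We call such a vertex a **crossing**. It multiplies $\tau_j$ by at least $9$.

**Lemma (ST2).** *Consider a simple vertex whose major lower edge has type $(\kappa,\Delta)$, and write $\Delta=e\rho$.*

*(a) If $\kappa=1$, then $\kappa^*=1$. The type $(1,2)$ is left unchanged.*

*(b) Let $\kappa=2$ and $\Delta\in\{3,6\}$. Then either $\rho$ is even and $\kappa^*=1$, or the vertex appears in this table.*

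| row | $\rho$ | $(\nu,\alpha)$ | upper type | indices of attached dicriticals |
|---|---|---|---|---|
| 1 | 1 | $(2\alpha-1,\alpha)$ | $(2,e)$ | none |
| 2 | 1 | | $(1,e)$ | $e$ |
| 3 | 3 | $(5,4)$ | $(4,3e)$ | $e,e$ |
| 4 | 3 | $(7,5)$ | $(3,2e)$ | $2e$ |
| 5 | 3 | | $(1,2e)$ or $(1,3e)$ | $e,2e$ or $e,e,e$ |
| 6 | 2 | $(4,3)$ | $(3,6)$ | $3$ |
| 7 | 6 | $(8,7)$ | | at least four equal to $1$ |
| 8 | 6 | $(16,11)$ | | one equal to $5$ |

*(c) If $\kappa=4$, $\Delta$ is odd and $\nu=2$, then $W\ge\Delta$.*

A vertex of row 1 is called **idle**. It has $r=\nu$.

*Proof.* If number $0$ is the pole, then (TR3) reads $\rho\kappa^*=h\kappa-\sum_{i\ge1}\kappa_i$. Here $h\le\rho$. If $h=\rho$, then all zeros are simple, and so have $\kappa_i>0$. Thus $\kappa^*<\kappa$ whenever number $0$ is the pole.

(a) Here $\alpha>\nu$, so there are no minor edges, and number $0$ must be a zero. By (TR3), $|\rho_0|\kappa^*=1$. Hence $\rho=1+(h-1)\nu$. If $\Delta=2$, this forces $h=\rho=1$.

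(b) All minor edges have $\kappa_i=1$, so (DC4) gives the indices.

Suppose number $0$ is the pole. Then $\kappa^*=1$, and there are $2h-\rho$ minor edges. For $\rho=1$ we get row 2. For $\rho=h=3$ we get row 5. The case $\rho=3$, $h=2$ would give $\nu+(\nu-\alpha)=3$, and so $(\nu,\alpha)=(2,1)$, contradicting $2\alpha>\nu$.

Suppose number $0$ is a zero. Then $r\ge2$ and $\nu=2\alpha-\rho$, with $\alpha$ coprime to $\rho$. That zero has order $\nu/r$ or $(\alpha-\rho)/r$, and the others have order $\nu$ or $\alpha-\rho$. If $h=1$, then $\rho\kappa^*=2-\kappa_0$. This gives row 1, row 2, or $\rho=2$ with $\kappa^*=1$. If $h\ge2$, then $\nu$ or $\alpha-\rho$ lies between $1$ and $\rho-1$, and we have three cases.

- For $\rho=2$ we get $\alpha=3$ and $r=4$, which is row 6.
- For $\rho=3$ we get $(\alpha,r)=(4,5)$, $(5,7)$ or $(5,2)$, which are rows 3, 4 and 5.
- For $\rho=6$ we get $\alpha=5$, $7$ or $11$. The first gives $\kappa^*=1$, and the last gives row 8. For $\alpha=7$ we have $|\rho_0|\in\{1,2,4\}$, with $6-|\rho_0|$ minor edges. The value $4$ gives $\kappa^*=1$, and the others give row 7.

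(c) Since $4\alpha-2$ is even and $\rho$ is odd, number $0$ is the pole. Some zero has odd order, which forces $\alpha=1$. Then $r\rho=2$, so $\rho=1$, and there is a minor edge of type $(1,-\Delta)$. ∎

**Lemma (ST3).** *Consider a fork with two major lower edges and $\kappa^*>1$.*

*(a) If both have type $(1,2)$, then $e=1$, $h=3$ and $(\nu,\alpha)=(3,5)$, and the upper type is $(2,3)$.*

*(b) They cannot have the types $(1,2)$ and $(2,3)$.*

*(c) If both have type $(2,3)$, then $e=1$ and $h=3$. Moreover, either $(\nu,\alpha,r)=(5,4,5)$ and the upper type is $(4,3)$, or $(\nu,\alpha)=(13,8)$.*

*Proof.* In (a) and (b) we have $\alpha>\nu$, so there are no minor edges.

(a) If number $0$ is a pole, then $r=1$ and $\nu\kappa^*=\ell/M=2$, so $\kappa^*=1$. Hence it is a zero, and (TR3) gives $\kappa^*=2$ and $\rho_0=-1$. Then $4/e=1+(h-2)\nu$, which gives the result.

(b) Here $e=1$. If neither pole is number $0$, then $\alpha=1$, which is impossible. So all zeros have order $\nu$, whence $\nu=5$ and $h=2$. Now (TR3) gives $2\kappa^*\le3$.

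(c) If $e=3$, then $h=\deg u=2$, so there is a single zero, of order $2$. This order does not divide $\nu=2\alpha-1$. So the zero gives a minor edge of type $(1,-6)$, contradicting $W\le5$.

Thus $e=1$, and $\nu=2\alpha-3$ is coprime to $6$. Since $W\le5$, some zero has $\kappa_i=0$. Its order divides $\nu$, and so is $1$ or $5$. If no zero had order $5$, this zero would be number $0$. The others would then have the common order $\alpha-3=1$, giving $h=7>\deg u$. So the zeros have orders $5$ and $1$, and $h=3$.

One of these orders equals $\nu$ or $\alpha-3$, so $\alpha=4$ or $8$. For $\alpha=4$ we have $r\in\{1,5\}$ and $4\kappa^*=3r+1$. ∎

Since the top edge is steep, (ST2) has the following consequence.

**(ST4)** *Above all forks no major edge has $\kappa=1$. If such an edge has type $(2,3)$, then a vertex of row 3 or 4 lies above it. This vertex has $\nu\ge5$ and forces $W\ge2$.*

**Lemma (ST5).** *We have $d=6$ or $d=8$, and one of the following holds.*

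*(I) There is one leaf, with $e=1$. Either its type is $(2,3)$ and $(d,\tau_1)$ is $(6,7)$ or $(8,17)$; or its type is $(3,4)$ and $(d,\tau_1)=(6,3)$; or its type is $(4,5)$ and $(d,\tau_1)=(8,5)$.*

*(II) There is one leaf, of type $(2,6)$, and $(d,\tau_1)=(8,1)$.*

*(III) There are two leaves, of type $(1,2)$.*

*(IV) There are two leaves, of type $(2,3)$, and $(d,\tau_1)=(8,1)$.*

*Proof.* For a given leaf write $\{m,n\}=\{m',n'\}$ with $r\mid n'$. By (TR5), $r$ divides $\kappa m'-1$, and the size is $e\kappa m'(n'/r)$.

If $\kappa\ge2$, a size at most $8$ forces $r=n'=\kappa m'-1\in\{3,5,7\}$. The type is then $(\kappa,e(\kappa+1))$, and $e=1$ except for the leaf of (II). If $\kappa=1$, the size is at least $3$. The sizes $3$ and $4$ then have type $(1,2)$, with $\{m,n\}=\{2,3\}$ and $\{3,4\}$ respectively. Size $5$ requires $m'=5$, so it cannot occur together with size $3$.

By (DC2), only three further possibilities remain. A single leaf with $\kappa=1$ contradicts (ST4). A single leaf of type $(2,3)$ with $d=4$ contradicts (ST4) and (DC6). Finally, let there be two leaves of types $(1,2)$ and $(2,3)$. Then $\alpha_2>\nu_2$, whereas rows 1 to 5 have $\alpha<\nu$. So the fork has rank $2$, and this contradicts (ST3)(b) and (ST4). ∎

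## Section 8: Six and Eight Sheets

**Lemma (ES1).** *The group $\Gamma$ is doubly transitive.*

*Proof.* Every primitive group of degree $6$ or $8$ is doubly transitive; see the tables in [DM]. So it suffices to exclude a field $K'$ strictly between $K$ and $L$.

The normalization of the $(F,G)$-plane in $K'$ ramifies along some curve $D'$, with index $\mu'\ge2$. The curves of $V$ over $D'$ are dicriticals; call them **marked**. A marked $D$ maps to the normalization of $D'$ by a polynomial, say of degree $\delta$. At a point where this polynomial has multiplicity $i$ we have $\mu_P\ge i\mu$. Hence $w\ge\mu\delta$, and the marked dicriticals have total weight at least $\mu'[L:K']$.

By (DC2), it follows that $[L:K']=2$ and that $D'$ is the only ramification curve. The unmarked dicriticals then have indices at most $2$ and total weight at most $3$. We draw three conclusions.

**(1) No lateral dicritical has odd index $\mu\ge3$.** Such a dicritical would be marked, with $\mu'\ge3$. All marked dicriticals have the same image, so by (DC3) they would all be lateral. Then $W\ge6$.

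**(2) If the dicriticals attached at rank $j$ have total weight at least $4$, then no vertex of rank $j$ has $\deg u=3$ and $h\ge2$.** One of these dicriticals is marked, so its image is the branch curve of $K'/K$. The valuation of rank $j$ on $K$ is given by a curve $E$ on a smooth compactification of the $(F,G)$-plane. This curve has coordinate $u$, and meets the rest of the boundary only at $u=0,\infty$. By (DC3), the branch curve misses the other points of $E$.

Over those points the covering ramifies only along $E$, and so is locally cyclic. Hence the residue extensions of $K'/K$ are unramified there. But if $\deg u=3$, then $L$ and $K'$ have the same residue field at the vertex. So $h=1$.

**(3) If the involution $\iota$ of $L/K'$ fixes the valuation of a vertex with $e=1$, then $u$ has no point of odd multiplicity which is the only point of that multiplicity in its fibre.** Indeed, $\iota$ induces a nontrivial involution of the $Z^r$-line preserving $u$. It would fix such a point, and at a fixed point the multiplicity is even.

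By (DC2), the leaves give all extensions to $L$ of the valuation of rank $1$ on $K$. So $\iota$ permutes them. If there are two leaves, then $\iota$ fixes the fork. To see this, recall that the valuations at infinity of the $(X,Y)$-plane form a tree [FJ, Appendix A]. The arc joining the leaves consists of valuations at which $F$ has a pole. So $\iota$ carries it to an arc of that tree with the same ends, that is, to itself. The fork is its unique point of least $\epsilon$.

We now go through (ST5).

In case (I) we have $r=n'$, so point number $0$ is the only simple point of its fibre. This contradicts (3).

In case (II), consider the first vertex above the leaf which is not idle. It has $\kappa^*>1$. Rows 6 and 8 contradict (1), and rows 3 and 4 contradict (2). Row 7 gives unmarked weight at least $4$.

In case (III), the fork has $e=1$ and $h=3$. Since $\infty$ is the only multiple point of its fibre, this contradicts (3). The same applies in case (IV) if all vertices between the leaves and the fork are idle.

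Otherwise, in case (IV), take the lowest rank at which one of those vertices is not idle. Row 2 contradicts (1). In rows 3 to 5 we have $3\mid2\alpha-\nu$, so the other vertex of that rank is not idle either. The attached weight is then at least $4$, contradicting (2). ∎

**Proof of Theorem A.** By (ES1) and (IN5),
$$\tau\le80\quad\text{if }d=6,\qquad \tau\le252-42W\quad\text{if }d=8. \tag{ES2}$$
We show that each case of (ST5) is impossible.

**Case (I) with type $(2,3)$, and case (III).** An edge of type $(2,3)$ lies above all forks. At the vertex just below it we have $\tau_j\ge7$ if $d=6$, and $\tau_j\ge17$ if $d=8$; in case (III), (ST3)(a) gives $\tau_j\ge19$. By (ST4) we get $\tau\ge25\tau_j$, contradicting (ES2).

**Case (I) with type $(3,4)$.** Here $\tau_2\ge13$ and $9\cdot13>80$, so the vertex of rank $2$ is a crossing. Thus $\nu=3\alpha-\rho>e\alpha$, with $e\rho=4$. This gives $\alpha\ge3$ and $\nu\ge5$. Hence $\tau\ge87$, contradicting (ES2).

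**Case (II).** Take the first vertex above the leaf which is not idle. In rows 3, 4 and 6 we have $W\ge3$ and $\tau_j\ge25$, and the upper edge is not steep. A later crossing gives $\tau\ge225>126$. In rows 7 and 8 we have $W\ge4$ and $\tau\ge113>84$. Both contradict (ES2).

**Case (I) with type $(4,5)$.** Suppose the vertex of rank $2$ is not a crossing. Then $9\tau_2\le252$, which forces $\nu_2=2$. By (ST2)(c), $W\ge5$, so $\tau\le42$. This is absurd, since $\tau\ge9\cdot21$.

So that vertex is a crossing. By (ST1), $e=1$ and $\nu=4\alpha-5$. If $\alpha\ge3$, then $\tau\ge263$. Hence $\alpha=2$, $\nu=r=3$, $\rho_0=-1$ and $\tau_2=49$. The other zeros have orders $3,1$ or $1,1,1,1$. Accordingly, the upper type is $(5,3)$ with $W\ge1$, or $(8,5)$ with $W\ge4$.

Since $\Xi\le6\Theta$, inequality (IN4) gives $\Theta^2(\tau-6)\le252$. So $\Theta\le2$ for every set of good principal dicriticals. There are three possibilities.

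*The upper type is $(8,5)$.* By (ES2) this is the top edge. The principal weight is at most $3$, so there is only one principal dicritical, and it is good. By (DC5), $\mu\sigma\ge5$. This gives $\Theta\ge3$, a contradiction.

*The upper type is $(5,3)$, and there is a vertex of rank $3$.* By (ES2), this vertex is the highest and has $\nu=2$. Also $W=1$, so it has no minor edges. Since $\rho$ is odd, number $0$ is a simple zero and $5\alpha-2=\rho$. So $\alpha=1$ and $r=h=2$. The top type is $(5,2)$, and $\tau=197$.

By (IN5), a good principal dicritical has weight $6$, so it is the only principal one. Moreover $\Theta=1$, so $\mu=2$ and $\sigma=1$. By (DC5) we get $N=1$ and $r=3$, and hence $\theta=-2/3$. Then $\phi$ has no negative exponent, contradicting (DC5).

*The top type is $(5,3)$.* Now $\tau=49$ and $\sum Nr\sigma=2$. If there are two principal dicriticals, both have $N=r=\sigma=1$. They separate at an integer level, so both are good, and together they give $\Theta=\Xi=2$.

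If there is only one, then $\mu\sigma\ge3$, and (DC5) excludes $\mu=\sigma=2$. So $\mu=3$, $\sigma=1$ and $r\le2$. Again $\Theta=2$ and $\Xi\ge2$.

In both cases $\sum(w-1)\le5$, and (IN4) gives $196\le210-24$, which is false.

**Case (IV).** Suppose the fork has rank greater than $2$. The two vertices of rank $2$ cannot both have $\kappa^*=1$, since then $W\ge6$. So one of them belongs to row 1, 3 or 4. In row 1, $\nu=r$ is coprime to $e=3$. In all three rows, therefore, $\nu_2\ge5$, $\alpha_2\ge3$ and $\tau_2\ge37$. Thus $\tau\ge148$, and $W\le2$.

As at the end of the proof of (ES1), a vertex which is not idle between the leaves and the fork would give $W\ge3$. So all these vertices are idle. By (ST3)(c), $\tau\ge25\cdot37$, contradicting (ES2).

Hence the fork has rank $2$. The pair $(\nu,\alpha)=(13,8)$ gives $\tau\ge265$. So $(\nu,\alpha,r)=(5,4,5)$, the upper type is $(4,3)$, and $\tau_2=41$. A further vertex would have $\nu=2$, giving $\tau\ge165$ and, by (ST2)(c), $W\ge3$. This contradicts (ES2). So the top type is $(4,3)$ and $\tau=41$. By (DC5) there is a single principal dicritical, with $N=r=\sigma=1$ and $\mu=3$.

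We claim that $\gamma=1$ is admissible for it. The fork has $N=1$ and level $4/5$. After a translation of $Y$, it is the monomial valuation with $\deg X=5$ and $\deg Y=-1$. For this valuation $F$ has degree $5ma-mb=M_\infty=\ell$. The chart of the dicritical is birational, and reads
$$Y=1/T,\qquad X=(\text{a polynomial in }T\text{ of degree}\le3)+ZT^4 .$$
So the total degree in $(T,Z)$ is the valuation of the fork, where $\epsilon=4/\ell$. Taking for $\mathcal X$ the projective $(T,Z)$-plane proves the claim.

Now apply (IN2) with $t=2$ and $w\le7$. We get
$$R^2\ge4(41+4)=180,\qquad \sum R_i^2=4,\qquad \sum R_{ij}^2\ge-2 .$$
But (IN3) gives $R^2\le7(8+12)=140$. This contradiction completes the proof. ∎

**Example (ES3).** The inequalities above do not by themselves exclude nine sheets. Take $(m,n)=(3,4)$ and a single leaf of type $(3,5)$, with $r=4$ and size $9$. Place above it one vertex with $(\nu,\alpha,r)=(4,3,4)$ and zeros of orders $4$ and $1$. The top type is $(3,2)$, and $\tau=89$ satisfies (IN4). The degrees are $48$ and $64$. This is one of the exceptional cases which Moh [Mo] excluded by a computation with the coefficients.
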